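# Matrix factorizations and symmetries of singularities: the classification of equivalences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the equivalences between the 2-periodic dg categories of matrix factorizations of arbitrary isolated hypersurface singularities, over any field of characteristic zero. Every equivalence comes from a change of coordinates and a spinor module, and is determined up to shift by its effect on the Jacobi ring. In particular, the group of autoequivalences is finite and explicit. We deduce a descent theorem, and compute the autoequivalences of the graded category for a class of weight systems that contains the simple and the fourteen exceptional ones.

**Contents**

1. Introduction
2. Categories of matrix factorizations and their kernels
3. Equivalences and changes of coordinates
4. Graded matrix factorizations
5. Table of autoequivalence groups

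## 1. Introduction

K. Saito asked for an algebraic construction of the root system attached to a regular system of weights [Sa]. Kajiura, Saito and Takahashi answered with a category. For a polynomial of type ADE, the graded matrix factorizations form the derived category of a Dynkin quiver [KST1], and the fourteen exceptional weight systems were treated in [KST2].

If the category is to replace the singularity, one must know whether the replacement creates new identifications or new symmetries. For smooth projective varieties with ample or anti-ample canonical bundle, Bondal and Orlov showed that it does not [BO]. For Calabi–Yau varieties it often does. The category MF(f) of ungraded matrix factorizations is Calabi–Yau, so the answer is not clear in advance.

Hua and Keller [HK] proved that the dg singularity category determines an isolated complex hypersurface singularity of given dimension, and Kalck [Ka] removed the condition on the dimension. Their argument recovers the Tjurina algebra and applies the Mather–Yau theorem. It produces some isomorphism of singularities, but does not describe the equivalence one started with. Huybrechts and Rennemo [HR] used the Jacobi ring in a similar way in the graded case. For Dynkin quivers, the autoequivalences were computed by Miyachi and Yekutieli [MY].

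The purpose of this paper is to determine the equivalences themselves. We prove that all of them are geometric, and that

$$\operatorname{Aut}\mathrm{MF}(f)\;\cong\;R_f\times\mathbb Z/2,$$

where $R_f$ is the finite group of automorphisms of the Jacobi ring induced by symmetries of $f$, and $\mathbb Z/2$ is generated by the shift. In physical terms, the only invertible defects of a Landau–Ginzburg model with an isolated critical point are the symmetry defects of Brunner and Roggenkamp [BR] and their shifts. The finiteness of the symmetry group modulo its connected part is classical [He, §13]. The condition modulo $J_f^2$ by which we describe $R_f$ is the preservation of Joyce's d-critical structure [J].

The paper is organized as follows. Section 2 recalls Dyckerhoff's description of functors by kernels [D] and defines the geometric equivalences. Section 3 states and proves the main theorem (Theorem 3.1). Its key step is that a matrix factorization whose endomorphism algebra is the quotient by a parameter ideal is a spinor module (Proposition 3.3). Section 4 treats the graded categories of [KST1], and Section 5 lists examples.

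These results fall short of the main problem behind [KST1], the reconstruction of primitive forms from a Lie theory, on which we make no progress. They also concern dg equivalences only: we prove nothing about triangle equivalences that are not known to lift.

## 2. Categories of matrix factorizations and their kernels

Let $K$ be a field of characteristic zero. Commutators and tensor products of $\mathbb Z/2$-graded objects follow the sign rule.

### 2.1. The category MF(f)

Let $P$ be a formal power series ring over $K$ with maximal ideal $\mathfrak m$, and let $W\in\mathfrak m$.

**Definition 2.1.** A *matrix factorization* of $W$ is a finite free $\mathbb Z/2$-graded $P$-module $X$ with an odd endomorphism $D$ such that $D^2=W$. It is *minimal* if the entries of $D$ lie in $\mathfrak m$. We write $\mathcal E(X)$ for the algebra of $P$-linear endomorphisms with differential $\partial=[D,-]$, and $\operatorname{End}(X)$ for its $\mathbb Z/2$-graded cohomology.

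Every matrix factorization is homotopy equivalent to a minimal one, and homotopy equivalent minimal ones are isomorphic. They form a $\mathbb Z/2$-graded dg category $\mathrm{MF}(W)$ with shift functor $T$.

**Lemma 2.2.** *A quasi-isomorphism between minimal $\mathbb Z/2$-graded complexes of finite free $P$-modules is an isomorphism.*

*Proof.* The cone is an acyclic 2-periodic complex of finite free modules. Its modules of cycles are syzygies of arbitrarily high order, hence free because $P$ is regular. So the cone is contractible, and the map is a quasi-isomorphism modulo $\mathfrak m$. There the differentials vanish. Nakayama's lemma finishes the proof. ∎

A *potential* is a series $f\in\mathfrak m^2\subset K[[x_1,\dots,x_n]]$ whose Jacobi ring

$$\operatorname{Jac}(f)=K[[x]]/J_f,\qquad J_f=(\partial_1f,\dots,\partial_nf),$$

is finite dimensional. By the splitting lemma we may choose coordinates $x=(x',x'')$ such that

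$$f=f_0(x')+q(x''),\qquad f_0\in\mathfrak m^3,$$

with $q$ a nondegenerate quadratic form. Then $\operatorname{Jac}(f)=\operatorname{Jac}(f_0)$. We fix a second potential $g=g_0(y')+q'(y'')$ in $m$ variables $y=(y',y'')$.

**Lemma 2.3** (Tougeron [To]). *If $F\equiv f_0\bmod J_{f_0}^2$, there is an automorphism $\psi$ of $K[[x']]$ with $\psi\equiv\mathrm{id}\bmod J_{f_0}$ and $\psi(f_0)=F$.*

*Proof.* Let $v$ be the gradient of $f_0$, and write $F-f_0=v^tCv$. For a square matrix $M$, Taylor's formula gives

$$f_0(x'+Mv)=f_0+v^t\big(M+M^tH(x',Mv)M\big)v.$$

The entries of $H$ lie in $\mathfrak m$ because $f_0\in\mathfrak m^3$. Hence $M\mapsto C-M^tH(x',Mv)M$ is an $\mathfrak m$-adic contraction. For its fixed point, $x'\mapsto x'+Mv$ takes $f_0$ to $F$. This map is an automorphism since $J_{f_0}\subset\mathfrak m^2$. ∎

### 2.2. Kernels

By a functor we mean a $K$-linear quasi-functor of $\mathbb Z/2$-graded dg categories. We use the following theorem of Dyckerhoff [D, §§4–6].

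**Theorem 2.4.** *The category of functors $\mathrm{MF}(f)\to\mathrm{MF}(g)$ is equivalent to the category of matrix factorizations of $g(y)-f(x)$ over $K[[x,y]]$, called kernels. Composition of functors corresponds to the tensor product over the intermediate variables. The identity corresponds to the Koszul factorization $\Delta_f$ of the diagonal. Multiplication by functions induces an isomorphism $\operatorname{Jac}(f)\cong\operatorname{End}(\Delta_f)$; in particular, the odd part of $\operatorname{End}(\Delta_f)$ vanishes.*

The algebra $\operatorname{End}(\Delta_f)$ is the Hochschild cohomology of $\mathrm{MF}(f)$. An equivalence with kernel $X$ therefore induces an isomorphism

$$\rho_X:\operatorname{Jac}(g)\to\operatorname{Jac}(f),$$

compatibly with composition. It is characterized by the property that $a(y)$ and $\rho_X(a)(x)$ define the same class in $\operatorname{End}(X)$.

### 2.3. Geometric equivalences

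Let $\varphi:K[[y']]\to K[[x']]$ be an isomorphism with $\varphi(g_0)=f_0$, and put $\varphi_i=\varphi(y'_i)$. Using difference quotients of $g_0$, write

$$g_0(y')-f_0(x')=\sum_i(y_i'-\varphi_i)\,b_i,\qquad b_i\in\mathfrak m^2,\quad b_i\equiv\varphi(\partial_ig_0)\bmod (y'-\varphi).\tag{2.1}$$

Let $\Lambda$ be the exterior algebra on generators $\theta_i$, with contractions $\iota_i$. The factorization

$$\Gamma_\varphi=\Big(K[[x',y']]\otimes\Lambda,\ \sum_i(y_i'-\varphi_i)\iota_i+b_i\theta_i\Big)$$

is the kernel of the equivalence $\mathrm{MF}(f_0)\to\mathrm{MF}(g_0)$ given by the change of coordinates.

Put $Q=q'(y'')-q(x'')$. A *spinor module* for $Q$ is a graded module $\Sigma$ over the Clifford algebra such that $\mathrm{Cl}(Q)\to\operatorname{End}_K(\Sigma)$ is an isomorphism. If one exists, it is unique up to parity. Clifford multiplication by the tautological vector makes $K[[x'',y'']]\otimes\Sigma$ a matrix factorization $\Gamma_\Sigma$ of $Q$.

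Matrix factorizations of a nondegenerate quadratic form correspond to graded Clifford modules [BEH]. Under this correspondence $\Gamma_\Sigma$ becomes the Morita bimodule $\Sigma$, so it is an invertible kernel. This is Knörrer periodicity [Kn], [Br].

**Definition 2.5.** The *geometric equivalence* attached to $(\varphi,\Sigma)$ is the equivalence $\mathrm{MF}(f)\to\mathrm{MF}(g)$ with kernel $\Gamma_{\varphi,\Sigma}=\Gamma_\varphi\boxtimes\Gamma_\Sigma$.

Since $\theta_i$ is a null-homotopy of $y_i'-\varphi_i$, this equivalence acts on Jacobi rings by $\varphi$.

## 3. Equivalences and changes of coordinates

### 3.1. Statement of the main theorem

Because $J_{f_0}$ and $J_{g_0}$ lie in $\mathfrak m^2$, any isomorphism $\rho:\operatorname{Jac}(g)\to\operatorname{Jac}(f)$ lifts to an isomorphism $\varphi:K[[y']]\to K[[x']]$. We call $\rho$ *admissible* if

$$\varphi(g_0)\equiv f_0\bmod J_{f_0}^2.$$

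By Taylor's formula this does not depend on the lift. By Lemma 2.3 it holds if and only if some lift satisfies $\varphi(g_0)=f_0$. Let $R_f$ be the group of admissible automorphisms of $\operatorname{Jac}(f)$.

**Theorem 3.1.** *Let $f$ and $g$ be potentials over $K$.*

1. *Every equivalence $\mathrm{MF}(f)\to\mathrm{MF}(g)$ is isomorphic to a geometric one. In particular, the categories are equivalent if and only if $f_0$ and $g_0$ differ by a change of coordinates over $K$ and $q'-q$ has a spinor module.*
2. *Suppose the categories are equivalent. Then $X\mapsto\rho_X$ maps the isomorphism classes of equivalences onto the admissible isomorphisms. Each fiber consists of two classes, $X$ and $TX$.*
3. *The group $R_f$ is finite, and the group of isomorphism classes of autoequivalences of $\mathrm{MF}(f)$ is $R_f\times\mathbb Z/2$.*

### 3.2. The proof of Theorem 3.1

The proof has four steps.

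- **Step 1.** The endomorphism algebra of an invertible kernel is the quotient by a parameter ideal.
- **Step 2.** A factorization with this property is determined, up to shift, by the ideal.
- **Step 3.** The ideal is that of a geometric equivalence.
- **Step 4.** We compute the group.

**Step 1. The annihilator of an invertible kernel.** Put $P=K[[x,y]]$ and $W=g-f$. Let $X$ be the minimal kernel of an equivalence. Choose a lift $\varphi$ of $\rho_X$, and put $\varphi_i=\varphi(y_i')$.

**Lemma 3.2.** *We have $\operatorname{End}(X)=(P/I)\cdot\mathrm{id}$, where*

$$I=(x'',\ y'',\ y'-\varphi,\ J_{f_0}).\tag{3.1}$$

*This ideal is generated by a system of parameters.*

*Proof.* Composition with $X$ is an equivalence between categories of kernels. It takes $\Delta_f$ to $X$ and commutes with multiplication by the source variables. Hence $K[[x]]\to\operatorname{End}(X)$ is surjective with kernel $J_f$. In the same way, $K[[y]]\to\operatorname{End}(X)$ is surjective with kernel $J_g$.

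So all generators in (3.1) vanish in $\operatorname{End}(X)$. Since $P/I=\operatorname{Jac}(f)$, they generate the annihilator. There are $n+m=\dim P$ of them, and $P/I$ has finite length. ∎

**Step 2. Factorizations attached to a parameter ideal.** In this step $P$ is any power series ring over $K$, the elements $z_1,\dots,z_r$ form a system of parameters, and

$$I=(z_1,\dots,z_r),\qquad A=P/I.$$

Then $\operatorname{gr}_IP=A[z_1,\dots,z_r]$ is a polynomial ring. If $W\in I^2$, its class in $I^2/I^3$ is a quadratic form over $A$. We denote its Clifford algebra by $\mathrm{Cl}(W,I)$.

**Proposition 3.3.** *Let $(X,D)$ be a minimal matrix factorization of $W$ with $\operatorname{End}(X)=A\cdot\mathrm{id}\cong A$.*

1. *We have $D=\sum z_aD_a$ for some odd $D_a\in\mathcal E(X)$. In particular $W\in I^2$. The reductions $\bar D_a$ modulo $I$ define an isomorphism*
$$\mathrm{Cl}(W,I)\cong\operatorname{End}_A(X/IX).$$
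2. *Any other minimal factorization of $W$ satisfying the same hypothesis, for the same ideal $I$, is isomorphic to $X$ or $TX$. These two are not isomorphic.*

*Proof.* (1) Choose odd $h_a\in\mathcal E(X)$ with $\partial h_a=z_a$. Let $\mathcal K$ be the Koszul complex of $z_1,\dots,z_r$, regarded as $\mathbb Z/2$-graded. The $z_a$ are central, so the Leibniz rule shows that

$$\kappa:\mathcal K\to\mathcal E(X),\qquad e_{a_1}\wedge\dots\wedge e_{a_j}\mapsto h_{a_1}\cdots h_{a_j}\quad(a_1<\dots<a_j),$$

is a chain map. The cohomology of each side is $A$, generated by the unit. Both complexes are minimal. By Lemma 2.2, $\kappa$ is an isomorphism of complexes.

It follows that $\mathcal E(X)$ has rank $2^r$ and that $\partial\mathcal E(X)\subset I\mathcal E(X)$. Thus the reduction of $D$ modulo $I$ lies in the graded center of $\operatorname{End}_A(X/IX)$. That center is $A$, which is even, while $D$ is odd. Hence $D=\sum z_aD_a$, and $W\in I^2$.

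Read the identity $D^2=W$ in $I^2/I^3$. It says that the $\bar D_a$ satisfy the relations of $\mathrm{Cl}(W,I)$. Read the identity $[D,h_b]=z_b$ in $I/I^2$. It says that

$$[\bar D_a,\bar h_b]=\delta_{ab}.\tag{3.2}$$

The $2^r$ ordered monomials in the $\bar D_a$ are linearly independent modulo $\mathfrak m$. Indeed, given a nontrivial relation, choose a longest monomial $\bar D_{a_1}\cdots\bar D_{a_j}$ occurring in it and apply the derivations $[\bar h_{a_1},-],\dots,[\bar h_{a_j},-]$. By (3.2), only the coefficient of that monomial survives, up to sign, which is a contradiction. Comparing ranks gives the isomorphism.

(2) Let $(X',D')$ be the second factorization. By (1), $X'/IX'$ is a graded module over $\mathrm{Cl}(W,I)=\operatorname{End}_A(X/IX)$, free over $A$ of the same rank as $X/IX$. By Morita theory, after replacing $X'$ by $TX'$ if necessary, there is an even isomorphism $X/IX\cong X'/IX'$ intertwining $\bar D_a$ and $\bar D'_a$. Lift it to identify $X$ and $X'$ as $P$-modules. Then $D'-D\in I^2\mathcal E(X)$.

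Suppose that $R=D'-D$ lies in $I^j\mathcal E(X)$, with $j\ge2$. Since $D'^2=D^2$,

$$\partial R=-R^2\in I^{j+2}\mathcal E(X).$$

So the leading term of $R$ is an odd cycle in $\operatorname{gr}_I\mathcal E(X)$, whose differential has degree one. By $\kappa$, this is the Koszul complex of the variables of $A[z_1,\dots,z_r]$, which has no odd cohomology. Hence there is an even $B\in I^{j-1}\mathcal E(X)$ with $R\equiv\partial B\bmod I^{j+1}$. As $2j-1\ge j+1$, we obtain

$$(1+B)D'(1+B)^{-1}\equiv D+R-\partial B\equiv D\pmod{I^{j+1}}.$$

We repeat this for $j=2,3,\dots$. The product of the conjugating matrices converges and gives $X'\cong X$.

Finally, $X\not\cong TX$ because $\operatorname{End}(X)$ is nonzero and has no odd part. ∎

**Step 3. Identification of the kernel.** Return to the situation of Step 1. By Proposition 3.3(1), $W\in I^2$. The substitution

$$x''=0,\qquad y''=0,\qquad y'=\varphi(x')$$

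takes $I$ to $J_{f_0}$ and $W$ to $\varphi(g_0)-f_0$. Hence $\rho_X$ is admissible. By Lemma 2.3 we may change the lift $\varphi$ so that $\varphi(g_0)=f_0$. This does not change $I$.

Now $\varphi(J_{g_0})=J_{f_0}$. By (2.1), the elements $y_i'-\varphi_i$ and $b_i$, together with $x''$ and $y''$, form a system of parameters generating $I$. In terms of them,

$$W=\sum_i(y_i'-\varphi_i)b_i+Q(x'',y'').$$

Reducing the isomorphism of Proposition 3.3(1) modulo $\mathfrak m$ therefore gives

$$\operatorname{End}_K(X/\mathfrak mX)\cong\operatorname{End}_K(\Lambda)\otimes\mathrm{Cl}(Q).$$

Thus $X/\mathfrak mX\cong\Lambda\otimes\Sigma$ for a spinor module $\Sigma$ of $Q$.

The kernel $\Gamma_{\varphi,\Sigma}$ is minimal and invertible, and it induces $\rho_X$. By Lemma 3.2 it has the same ideal $I$ as $X$. By Proposition 3.3(2), $X$ is isomorphic to $\Gamma_{\varphi,\Sigma}$ or to its shift, and the shift is $\Gamma_{\varphi,T\Sigma}$. This proves (1).

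The ideal $I$ depends only on $\rho_X$, so the same argument shows that each fiber of $X\mapsto\rho_X$ has exactly two elements. Every admissible isomorphism is induced by some $\Gamma_{\varphi,\Sigma}$. This proves (2).

**Step 4. The group.** By (2), the autoequivalences form a central extension of $R_f$ by $\langle T\rangle=\mathbb Z/2$. The group of symmetries of $f_0$ maps onto $R_f$ and acts on $\mathrm{MF}(f)$ by the kernels $\Gamma_\varphi\boxtimes\Delta_q$. To split the extension, it suffices to show that $\Gamma_\varphi\cong\Delta_{f_0}$ whenever $\varphi\equiv\mathrm{id}\bmod J_{f_0}$.

By (2), the only alternative is $\Gamma_\varphi\cong T\Delta_{f_0}$. Since $b_i\in\mathfrak m^2$, the coefficient of $y_i'$ in the linear part of the differential is $\iota_i$, for both $\Gamma_\varphi$ and $\Delta_{f_0}$. The common kernel of the $\iota_i$ is the even line $\Lambda^0$. An isomorphism preserves this line modulo $\mathfrak m$, so it cannot be odd.

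It remains to prove finiteness. Admissibility is a polynomial condition, so $R_f$ is the group of $K$-points of a closed subgroup of the linear algebraic group $\operatorname{Aut}\operatorname{Jac}(f)$. A tangent vector at the identity lifts to a vector field $\sum v_i\partial_i$ with

$$\sum v_i\,\partial_if_0\in J_{f_0}^2.$$

The $\partial_if_0$ form a regular sequence, hence a basis of $J_{f_0}/J_{f_0}^2$ over $\operatorname{Jac}(f)$. So all $v_i$ lie in $J_{f_0}$, and the tangent vector is zero. The group is therefore finite, and Theorem 3.1 is proved. ∎

**Remark 3.4.** The critical point must be isolated. For the zero function in three variables, consider the kernels

$$X_\pm=\Big(K[[x,y]]\otimes\Lambda(\theta_1,\theta_2,\theta_3),\ \sum_i(y_i-x_i)\theta_i\pm\theta_1\theta_2\theta_3\Big).$$

In the composite of $X_+$ and $X_-$, eliminating the intermediate variables identifies the two sets of $\theta$'s, and the cubic terms cancel. So these kernels are mutually inverse. But the minimal model of $X_+$ has total rank $6$, whereas the graph of a change of coordinates has total rank $8$.

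### 3.3. The ground field

The Brauer–Wall groups of $\mathbb C$ and $\mathbb R$ are cyclic of orders $2$ and $8$. Theorem 3.1 thus gives a converse to complex and real Knörrer periodicity [Kn], [Br].

**Corollary 3.5.** *Over $\mathbb C$, we have $\mathrm{MF}(f)\simeq\mathrm{MF}(g)$ if and only if $f_0$ and $g_0$ differ by a change of coordinates and $n\equiv m\bmod 2$. Over $\mathbb R$, the same holds with the second condition replaced by congruence modulo $8$ of the signatures of $q$ and $q'$.*

The next consequence uses the description of individual equivalences.

**Corollary 3.6.** *Let $L/K$ be a finite Galois extension, and let $f\in\mathfrak m^3\subset L[[x]]$ be a potential. Suppose $\mathrm{MF}(f)$ is Morita equivalent to $\mathcal C\otimes_KL$ for some $K$-linear $\mathbb Z/2$-graded dg category $\mathcal C$. Then $f$ has coefficients in $K$ in suitable coordinates.*

*Proof.* The Galois group $G$ acts semilinearly on the Hochschild cohomology $\operatorname{Jac}(f)$. The action of $\sigma\in G$ comes from an $L$-linear equivalence between $\mathrm{MF}({}^\sigma\!f)$ and $\mathrm{MF}(f)$. By Theorem 3.1 it lifts to a $\sigma$-semilinear automorphism of $L[[x]]$ fixing $f$.

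All these lifts form an extension of $G$ by the group $N$ of symmetries of $f$ that are congruent to the identity modulo $J_f$. Since $J_f\subset\mathfrak m^2$, the logarithm identifies $N$ with the Lie algebra of vector fields that kill $f$ and have coefficients in $J_f$. Hence $N$ is complete for the filtration by order, and the successive quotients are $L$-vector spaces.

The finite group $G$ has no higher cohomology with such coefficients. So the extension splits, by successive approximation. We obtain a semilinear action of $G$ on $L[[x]]$ fixing $f$. By Hilbert's Theorem 90 and averaging, there are invariant coordinates. In these, $f$ has coefficients in $K$. ∎

## 4. Graded matrix factorizations

Now let $K=\mathbb C$. Fix positive weights $a_1,\dots,a_n$ and a degree $h$ with $\gcd(a_1,\dots,a_n,h)=1$, and put

$$\epsilon=a_1+\dots+a_n-h.$$

Let $f$ and $g$ be potentials of this weight system. Graded Knörrer periodicity removes quadratic variables in pairs. So we assume that $f=f_0(x')$ or $f=f_0(x')+z^2$, with all weights of $x'$ less than $h/2$, and likewise for $g$.

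Let $\mathrm{HMF}^{gr}(f)$ be the category of graded matrix factorizations, with its standard dg enhancement. The degree shift $\tau$ and the shift $T$ satisfy $\tau^h=T^2$. We set

$$\Xi=\langle\tau,T\mid\tau T=T\tau,\ \tau^h=T^2\rangle,$$

and let $G_f$ be the group of graded automorphisms of $\mathbb C[x']$ that fix $f_0$.

A root of unity $\zeta\in\mu_h$ acts by $x_i\mapsto\zeta^{a_i}x_i$. We embed $\mu_h$ in $G_f\times\Xi$ by

$$\zeta\mapsto(\zeta|_{x'},c_\zeta),$$

where $c_\zeta=\tau^{h/2}T^{-1}$ if $z$ is present and $\zeta$ changes its sign, and $c_\zeta=1$ otherwise.

**Theorem 4.1.**

1. *Every dg equivalence $\mathrm{HMF}^{gr}(f)\to\mathrm{HMF}^{gr}(g)$ that commutes with $\tau$ up to isomorphism is a graded change of coordinates followed by an element of $\Xi$.*
2. *The autoequivalences commuting with $\tau$ form the group $(G_f\times\Xi)/\mu_h$. The subgroup $\langle\tau\rangle$ has index $2|G_f|/h$ in it.*
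3. *If $\gcd(\epsilon,h)=1$, every dg equivalence commutes with $\tau$.*

*Proof.* By [BFK], dg functors between these categories correspond to factorizations of $g-f$ graded by $\mathbb Z^2/\mathbb Z(h,-h)$. Let $U$ be the functor that keeps only the total degree, and let $\operatorname{Ind}$ be its adjoint.

For a $\mathbb Z$-graded factorization $X$, the kernel $\operatorname{Ind}X$ represents the tensor product with $X$. Moreover,

$$U\operatorname{Ind}X=\bigoplus_{\zeta\in\mu_h}X_\zeta,\qquad \operatorname{Ind}X_\zeta\cong\operatorname{Ind}X,\tag{4.1}$$

where $X_\zeta$ is the twist of $X$ by $\zeta$ in the source variables. All the graded categories involved are Krull–Schmidt.

(1) Let $\mathcal X$ be the minimal kernel of an equivalence commuting with $\tau$. Then there is a strict isomorphism $s:\mathcal X\to\mathcal X(1,-1)$. Its power $s^h$ is a unit in the finite dimensional algebra of strict degree zero endomorphisms of $\mathcal X$. So $s^h$ has an $h$-th root that is a polynomial in $s^h$. Dividing $s$ by this root, we may assume $s^h=1$. Then

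$$\mathcal X\cong\operatorname{Ind}X,\qquad X=U\mathcal X/(s-1).$$

Write the inverse equivalence in the same way as $\operatorname{Ind}Y$. Then $\operatorname{Ind}(Y\otimes X)\cong\operatorname{Ind}\Delta_f$. Apply $U$ and count indecomposable summands in (4.1). This shows that $Y\otimes X\cong(\Delta_f)_\zeta$ for some $\zeta$. The same holds for $X\otimes Y$. Hence the completion $\widehat X$ is an invertible kernel.

The isomorphism $\rho_{\widehat X}$ is graded, so it has a graded lift $\varphi$. The ideal $J_{f_0}$ is generated in degrees greater than $h/2$, so $J_{f_0}^2$ has no nonzero element of degree $h$. Admissibility therefore forces $\varphi(g_0)=f_0$.

Extend $\varphi$ by the identity on $z$, and let $\Gamma_\varphi$ now denote its graded graph. By Theorem 3.1, $\widehat X\cong T^e\widehat\Gamma_\varphi$ for some $e$. The space of morphisms between them is a graded free module of rank one over the Jacobi ring. A homogeneous generator of it is an isomorphism $X\cong\tau^jT^e\Gamma_\varphi$ for some $j$.

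(2) The argument above shows that $G_f\times\Xi$ maps onto the group of invertible $\mathbb Z$-graded kernels.

This map is injective. If $\tau^jT^e\Gamma_\varphi\cong\Delta_f$, then $\varphi\equiv\mathrm{id}\bmod J_{f_0}$, and so $\varphi=\mathrm{id}$ for reasons of degree. Since the only homogeneous units of $\operatorname{End}(\Delta_f)$ are constants, $\tau^jT^e=1$ in $\Xi$.

By (4.1), the kernel of $\operatorname{Ind}$ on this group consists of the $(\Delta_f)_\zeta$. Changing the sign of $z$ interchanges the two factors in the factorization of the difference of squares. It therefore acts as $\tau^{h/2}T^{-1}$. So the kernel of $\operatorname{Ind}$ is the subgroup $\mu_h$ defined above.

Finally, $\langle\tau\rangle$ is infinite cyclic of index two in $\Xi$, so it meets $\mu_h$ trivially. This gives the index.

(3) The Serre functor is $\tau^{-\epsilon}T^{n-2}$ [FK]. If $\gcd(\epsilon,h)=1$, then $\tau$ is a product of powers of the Serre functor and of $T$, by the same formula for $f$ and for $g$. Every dg equivalence commutes with both. ∎

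Part (3) applies to the weight systems of type ADE, where $\epsilon=1$, and to all regular weight systems with $\epsilon=-1$. These include the fourteen exceptional ones. For any such weight system, the dg category determines the polynomial up to a graded change of coordinates, and part (2) gives the whole group of autoequivalences.

## 5. Table of autoequivalence groups

The table lists examples with $\gcd(\epsilon,h)=1$. The last column is the index of $\langle\tau\rangle$ in the group of all dg autoequivalences of $\mathrm{HMF}^{gr}(f)$.

| Type | $f$ | $h$ | order of $G_f$ | index |
|---|---|---|---|---|
| $A_l$, $l\ge2$ | $x^{l+1}$ | $l+1$ | $l+1$ | 2 |
| $D_4$ | $x^2y+y^3+z^2$ | 6 | 18 | 6 |
| $D_l$, $l\ge5$ | $x^2y+y^{l-1}+z^2$ | $2l-2$ | $2l-2$ | 2 |
| $E_6$ | $x^3+y^4+z^2$ | 12 | 12 | 2 |
| $E_7$ | $x^3+xy^3+z^2$ | 18 | 9 | 1 |
| $E_8$ | $x^3+y^5+z^2$ | 30 | 15 | 1 |
| $E_{12}$ | $x^3+y^7+z^2$ | 42 | 21 | 1 |
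| $E_{14}$ | $x^3+y^8+z^2$ | 24 | 24 | 2 |
| $W_{12}$ | $x^4+y^5+z^2$ | 20 | 20 | 2 |
| $U_{12}$ | $x^3+y^3+z^4$ | 12 | 72 | 12 |

When $f_0$ is a sum of pure powers, a graded symmetry preserves the Hessian determinant up to a scalar. This determinant is a monomial, so the symmetry permutes the variables up to roots of unity. The case $D_4$ is of this form after a linear change of coordinates. For $D_l$ with $l\ge5$ and for $E_7$, comparing coefficients shows that all graded symmetries are diagonal.

In the ADE rows, the index is the order of the automorphism group of the Dynkin diagram. Through the equivalence of [KST1], this agrees with the computation of Miyachi and Yekutieli [MY].
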